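\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\et}{\quad\mbox{and}\quad}
\newcommand{\cf}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Littlewood's problem with prescribed signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Littlewood's conjecture predicts that $n\,|n\alpha-r|\,|n\beta-s|$ takes
arbitrarily small values.  We show that this becomes false when the signs of
the two errors are prescribed, even for algebraically independent $\alpha$ and
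$\beta$: there are such numbers with $n\{n\alpha\}\{n\beta\}\ge 1/300$ for
every $n\ge 1$.  The same pair violates the one-sided form of the dual
conjecture.  Using a theorem of Shkredov, we also show that the exceptional
pairs with $1,\alpha,\beta$ linearly independent over $\bQ$ form a set of
positive Hausdorff dimension, in contrast with the theorem of Einsiedler, Katok
and Lindenstrauss.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

For a real number $t$, let $\{t\}$ denote its fractional part and $\|t\|$ its
distance to the nearest integer.  Littlewood's conjecture asserts that any real
numbers $\alpha$ and $\beta$ satisfy
\begin{equation}
\label{intro:eq:LC}
 \inf_{n\ge 1} n\,\|n\alpha\|\,\|n\beta\|=0.
\end{equation}
Cassels and Swinnerton-Dyer \cite{CS1955} showed that it has a dual form, which
concerns the small values of $|xy|\,\|x\alpha+y\beta\|$.  Einsiedler, Katok and
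Lindenstrauss \cite{EKL2006} proved that the pairs for which
\eqref{intro:eq:LC} fails form a set of Hausdorff dimension zero.  See
\cite{Bu2014} for a survey.

The errors $n\alpha-r$ and $n\beta-s$ which make the product small may have any
signs.  We consider here the question of whether these signs can be prescribed.
Upon replacing $\alpha$ or $\beta$ by its opposite, it amounts to asking whether
\begin{equation}
\label{intro:eq:signed}
 \inf_{n\ge 1} n\,\{n\alpha\}\,\{n\beta\}=0.
\end{equation}
This holds for almost every $\alpha$ and every $\beta$, since then already
$\inf n\{n\alpha\}=0$.  It fails for a trivial reason when $\alpha$ is badly
approximable and $\beta=-\alpha$, because the points
$(\{n\alpha\},\{n\beta\})$ then lie on a segment that stays away from the
origin.  So the question is about the pairs for which $1,\alpha,\beta$ are
linearly independent over $\bQ$, in which case these points are uniformly
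distributed in the unit square.  We answer it in the negative, together with
its dual.

\begin{theorem}
\label{intro:thm1}
There exist algebraically independent real numbers $\alpha$ and $\beta$ such that
\begin{itemize}
\item[$1)$] $n\,\{n\alpha\}\,\{n\beta\}\ge 1/300$ for each integer $n\ge 1$;
\smallskip
\item[$2)$] $xy\,\{x\alpha+y\beta\}\ge 1/300$ for each pair of integers $x,y\ge 1$.
\end{itemize}
\end{theorem}

Part 1) is best possible up to the value of the constant, since every
irrational $\alpha$ satisfies $n\{n\alpha\}<1$ for infinitely many $n$.  The
proof of the theorem is elementary and self-contained.  When we combine it with
a counting result from the recent preprint \cite{Shk2026} of Shkredov on
Zaremba's conjecture, we find that the theorem of \cite{EKL2006} does not
survive the constraint either.

\begin{theorem}
\label{intro:thm2}
Let $\cE$ be the set of points $(\alpha,\beta)\in\bR^2$ such that
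$1,\alpha,\beta$ are linearly independent over $\bQ$ and
\[
 \inf_{n\ge 1} n\,\{n\alpha\}\,\{n\beta\}>0,
 \qquad
 \inf_{x,y\ge 1} xy\,\{x\alpha+y\beta\}>0.
\]
Then the Hausdorff dimension of $\cE$ is at least $1/(4+\sqrt2)=0.184\ldots$
\end{theorem}

The pairs that we construct do satisfy \eqref{intro:eq:LC}.  To be more precise,
call a choice of signs $(\sigma,\tau)\in\{\pm1\}^2$ \emph{attainable} for
$(\alpha,\beta)$ if, for each $\epsilon>0$, there are integers $n\ge 1$, $r$,
$s$ with
\[
 \sigma(n\alpha-r)>0,\quad \tau(n\beta-s)>0
 \et
 n\,|n\alpha-r|\,|n\beta-s|<\epsilon.
\]

\begin{cor}
\label{intro:cor1}
Fix one of the four choices of signs and a non-empty open subset of $\bR^2$.
Consider the points $(\alpha,\beta)$ of this subset, with $1,\alpha,\beta$
linearly independent over $\bQ$, for which that choice is not attainable while
the other three are.  They form a set of Hausdorff dimension at least
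$1/(4+\sqrt2)$.
\end{cor}

As far as we know, the only lower bounds previously available in
\eqref{intro:eq:signed} for independent pairs were those which hold without
signs.  Improving on Bugeaud and Moshchevitin \cite{BM2011}, Badziahin
\cite{Ba2013} showed that the pairs with
\[
 \inf_{n\ge 3}\, n\,(\log n)(\log\log n)\,\|n\alpha\|\,\|n\beta\|>0
\]
form a set of full dimension, and he proved the corresponding dual statement.
Theorem \ref{intro:thm1} removes both logarithmic factors for one choice of
signs.  It also has the following consequence for weighted approximation.

\begin{cor}
\label{intro:cor2}
There exist algebraically independent real numbers $\alpha$ and $\beta$ such that
\[
 \max\big(n^{t}\{n\alpha\},\ n^{1-t}\{n\beta\}\big)\ge 1/18
\]
for each integer $n\ge 1$ and each $t\in[0,1]$.
\end{cor}

For the distance to the nearest integer, Badziahin, Pollington and Velani
\cite{BPV2011} proved a statement of this kind for any finite set of weights
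$t$, and An \cite{An2016} extended it to countable sets, with a constant that
depends on the weight.  In another direction, Theorem \ref{intro:thm1} gives a
uniformly distributed Kronecker sequence in the square whose $n$-th point has a
product of coordinates $\gg 1/n$.  This property, which is useful for
integrating singular functions, is known for the sequences of Halton and Sobol'
(see \cite{Ow2006,HKZ2005}).

Sign constraints were first studied for the maximum norm.  For independent
pairs, Schmidt \cite{Sc1976} showed that
$\max(x,y)^\gamma\|x\alpha+y\beta\|$ takes arbitrarily small values at positive
integers $x,y$, where $\gamma$ is the golden ratio.  Moshchevitin \cite{Mo2012}
showed that the exponent cannot be taken close to $2$, and Roy \cite{Ro2014}
proved that $\gamma$ is optimal.  Question \eqref{intro:eq:signed} is a
multiplicative counterpart of that problem.  We do not know of a place where it
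is stated explicitly.

Two other strengthenings of Littlewood's conjecture were disproved recently.
Schleischitz \cite{Schl2026} refuted its uniform version (see also
\cite{Mo2026a,Shu2026}).  The counterexamples to that version control the
product only along a sequence of scales.  Moshchevitin \cite{Mo2026b} refuted
its inhomogeneous version, which Shapira \cite{Sha2011} had proved for almost
all pairs.  Moshchevitin's result is the closest to ours.  As in his
construction, we obtain $(\alpha,\beta)$ as a limit of rational points whose
coordinates are modified in turn.  In his setting, a half-integer shift keeps
each factor away from zero for reasons of parity.  No shift is available in
\eqref{intro:eq:signed}.  We rely instead on fractions with bounded partial
quotients, which also appear in \cite{Schl2026,Mo2026a}.  The new point is a
recursion in which these fractions reproduce themselves with no loss in the
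bound.

In Section \ref{sec:chains} we describe the sequences of rational points that we
use, and we state a general lower bound for their limits.  It is proved in
Section \ref{sec:proof}, after preliminaries on continued fractions in Section
\ref{sec:cf}.  Section \ref{sec:cons} contains the recursion and the proof of
Theorem \ref{intro:thm1}.  Theorem \ref{intro:thm2} and the corollaries are
proved in Section \ref{sec:dim}, which is the only place where \cite{Shk2026}
is used.

\section{Chains of rational points with congruence constraints}
\label{sec:chains}

Fix a real number $\mu$ with $0<\mu\le 1$.  When we write a point of $\bQ^2$ in
the form $(a/Q,b/R)$, it is understood that both fractions are reduced and have
positive denominators.

\begin{definition}
\label{chains:def:regular}
Let $Q\ge 1$ be an integer.  An integer $p$ is \emph{$\mu$-regular modulo $Q$}
if it is prime to $Q$ and if $|uv|\ge \mu Q$ for all non-zero integers $u,v$
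with $v\equiv pu \pmod Q$.
\end{definition}

Equivalently, $p$ is prime to $Q$ and $u\|up/Q\|\ge\mu$ for $1\le u<Q$.  Every
integer is $\mu$-regular modulo $1$.  It is classical that, if the partial
quotients of a reduced fraction $p/Q$ are at most $M_0$, then $p$ is
$1/(M_0+2)$-regular modulo $Q$.

\begin{definition}
\label{chains:def:chain}
A \emph{$\beta$-step} replaces a point $(a/Q,b/R)$ by a point $(a/Q,b'/R')$
such that
\begin{itemize}
\item[(C1)] $bR'-b'R=1$ and $R'\ge 2QR$;
\smallskip
\item[(C2)] one of the integers $Ra$ and $R'a$ is congruent to $-1$ modulo $Q$,
 and the other is $\mu$-regular modulo $Q$.
\end{itemize}
An \emph{$\alpha$-step} is defined by exchanging the roles of the two
coordinates.  A \emph{$\mu$-chain} is a sequence of points
$(\alpha_i,\beta_i)=(a_i/Q_i,b_i/R_i)$, $i\ge 0$, which starts at $(0/1,0/1)$
and in which the passage from index $i$ to index $i+1$, called the step of
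index $i$, is an $\alpha$-step or a $\beta$-step.  The chain is \emph{complete}
if it has infinitely many steps of each kind.
\end{definition}

Thus a $\beta$-step decreases the second coordinate by $1/(RR')$.  All our lower
bounds come from the next statement.

\begin{theorem}
\label{chains:thm}
Each $\mu$-chain converges, and its limit $(\alpha,\beta)$ has the following
properties.
\begin{itemize}
\item[$1)$] We have $n(n\alpha-r)(n\beta-s)\ge \mu/37$ for all integers $n,r,s$
 for which the three factors are positive.
\smallskip
\item[$2)$] We have $xy(x\alpha+y\beta-z)\ge \mu/37$ for all integers $x,y,z$
 for which the three factors are positive.
\smallskip
\item[$3)$] If the chain is complete, then $1,\alpha,\beta$ are linearly
 independent over $\bQ$ and
 $\inf_{n\ge1}n\{-n\alpha\}=\inf_{n\ge1}n\{-n\beta\}=0$.
\end{itemize}
\end{theorem}

It is not clear from the definition that complete chains exist.  In a
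$\beta$-step, condition (C1) determines $R'$ modulo $R$ and condition (C2)
restricts it modulo $Q$.  To go on with an $\alpha$-step, we also need to
control $Qb'$ modulo the new denominator $R'$, with the same constant $\mu$.  We
will see that this control is automatic when $R'$ is of the order of $QR$.  The
reason is that a continued fraction for $Qb'/R'$ is then obtained by
concatenating one for $Qb/R$ with one for a fraction of denominator $Q$.

\section{Continued fractions with signs}
\label{sec:cf}

We need a class of continued fractions which is stable under change of sign,
reversal and concatenation.  For an integer $M\ge 4$, let $\cW_M$ be the set of
finite words $w=(c_1,\dots,c_k)$, with $k\ge0$, whose letters are integers with
$2\le|c_i|\le M$, and in which neither $(2,2)$ nor $(-2,-2)$ occurs as a pair of
consecutive letters.  If $w\in\cW_M$, then its opposite $-w=(-c_1,\dots,-c_k)$
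and its reverse $\overline w=(c_k,\dots,c_1)$ also belong to $\cW_M$.  We define
\[
 \cf{\emptyset}=0
 \et
 \cf{c_1,\dots,c_k}=\frac{1}{c_1-\cf{c_2,\dots,c_k}},
\]
so that $\cf{-w}=-\cf{w}$.  The first lemma shows that no denominator vanishes.

\begin{lemma}
\label{cf:lemma1}
Let $w=(c_1,\dots,c_k)\in\cW_M$ with $k\ge1$.  Then $\cf{w}$ has the sign of
$c_1$ and $|\cf{w}|<2/3$.  If $|c_1|\ge 3$, then $|\cf{w}|<1/2$.
\end{lemma}

\begin{proof}
We use induction on $k$, and set $\theta=\cf{c_2,\dots,c_k}$.  If $|c_1|\ge3$,
then $c_1-\theta$ has the sign of $c_1$ and absolute value greater than $7/3$.
If $c_1=2$, then $k=1$ or $c_2<0$ or $c_2\ge 3$.  In each case we have
$\theta<1/2$, thus $c_1-\theta>3/2$.  The case $c_1=-2$ is symmetric.
\end{proof}

For $w=(c_1,\dots,c_k)\in\cW_M$, put $(p_{-1},q_{-1})=(-1,0)$, $(p_0,q_0)=(0,1)$
and
\[
 (p_i,q_i)=c_i(p_{i-1},q_{i-1})-(p_{i-2},q_{i-2}) \quad (1\le i\le k).
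\]
For $0\le i\le k$, put also $\theta_i=\cf{c_{i+1},\dots,c_k}$ and
$\rho_i=\cf{c_i,\dots,c_1}$.  The usual inductions show that $q_i\neq0$ and that
\begin{equation}
\label{cf:eq:basic}
 p_iq_{i-1}-p_{i-1}q_i=1,
 \qquad
 \rho_i=\frac{q_{i-1}}{q_i},
 \qquad
 \cf{w}=\frac{p_i-p_{i-1}\theta_i}{q_i-q_{i-1}\theta_i}.
\end{equation}
In particular $\cf{c_1,\dots,c_i}=p_i/q_i$.  Taking $i=k$, we see that $\cf{w}$
and $\cf{\overline w}$ have the same reduced denominator $Q=|q_k|$, and that
\begin{equation}
\label{cf:eq:mirror}
 \cf{w}=p/Q \et \cf{\overline w}=\overline p/Q
 \quad\text{with}\quad p\,\overline p\equiv 1\pmod Q.
\end{equation}
Finally, let $\delta_i=q_i\cf{w}-p_i$, so that $\delta_{-1}=1$ and $\delta_k=0$.
From \eqref{cf:eq:basic} we obtain
\begin{align}
 q_i\delta_{i-1}&=\frac{1}{1-\rho_i\theta_i} &&(0\le i\le k),
 \label{cf:eq:delta1}\\
 q_i\delta_i&=\frac{\theta_i}{1-\rho_i\theta_i}
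   =\frac{1}{c_{i+1}-\theta_{i+1}-\rho_i} &&(0\le i<k).
 \label{cf:eq:delta2}
\end{align}

\begin{definition}
For an integer $Q\ge1$, we denote by $\cB_M(Q)$ the set of integers $p$ prime to
$Q$ such that $p/Q\equiv\cf{w}\pmod 1$ for some $w\in\cW_M$.
\end{definition}

This set is a union of classes modulo $Q$.  It is stable under $p\mapsto -p$
and, by \eqref{cf:eq:mirror}, under inversion modulo $Q$.  The empty word shows
that $\cB_M(1)=\bZ$.

\begin{lemma}
\label{cf:lemma2}
Let $M\ge4$ and $Q\ge 1$ be integers.
\begin{itemize}
\item[$1)$] Each element of $\cB_M(Q)$ is $1/(M+4)$-regular modulo $Q$.
\item[$2)$] If $p$ is $\mu$-regular modulo $Q$ and $M\ge 2+1/\mu$, then
 $p\in\cB_M(Q)$.
\end{itemize}
\end{lemma}

\begin{proof}
For part 1), we may assume that $p/Q=\cf{w}$ with $w\in\cW_M$.  Let $u$ and
$v=pu-hQ$ be non-zero integers, where $h\in\bZ$.  Let $i\ge 0$ be the smallest
index with $|\delta_i|\le 1/(2|u|)$.  Then $|\delta_{i-1}|>1/(2|u|)$, also when
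$i=0$.  As \eqref{cf:eq:delta1} and Lemma \ref{cf:lemma1} give
$|q_i\delta_{i-1}|<2$, we get $|q_i|<4|u|$.  Consider the integer
\[
 up_i-hq_i=q_iv/Q-u\delta_i.
\]
If it is non-zero, then $|q_iv|/Q\ge 1/2$, and so $|uv|>Q/8$.  If it is zero,
then $(u,h)=t(q_i,p_i)$ for a non-zero integer $t$, and $v/Q=t\delta_i$.  Since
$v\ne0$, we have $i<k$, and \eqref{cf:eq:delta2} yields
$|uv|/Q\ge|q_i\delta_i|>1/(M+2)$.  In both cases $|uv|\ge Q/(M+4)$.

For part 2), we may assume that $\theta_0=p/Q$ satisfies $|\theta_0|\le1/2$.  As
long as $\theta_i\neq0$, let $c_{i+1}$ be an integer nearest to $1/\theta_i$ and
put $\theta_{i+1}=c_{i+1}-1/\theta_i$.  Then $|\theta_{i+1}|\le 1/2$ and
$|c_{i+1}|\ge2$.  The denominators of the $\theta_i$ decrease, so the process
stops and gives $p/Q=\cf{c_1,\dots,c_k}$.  If $c_{i+1}=2$, then
$1/\theta_i\ge2$, thus $\theta_{i+1}\le 0$ and the next letter, if any, is
negative.  Similarly, a letter that follows $-2$ is positive.  So the word
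belongs to $\cW_{M'}$ for some $M'$, and the above formulas apply to it.  For
$0\le i<k$, the integers $u=q_i$ and $v=Q\delta_i$ are non-zero and satisfy
$v\equiv pu\pmod Q$.  Thus $|q_i\delta_i|\ge\mu$, and \eqref{cf:eq:delta2} gives
$|c_{i+1}|<2+1/\mu\le M$.
\end{proof}

\section{Proof of Theorem \ref{chains:thm}}
\label{sec:proof}

We will show that each integer point is governed by a single step of the chain.
Condition (C2) for that step is then exploited through the following lemma.  The
lattices in its second part are those which occur in White's description of the
empty lattice tetrahedra \cite{Wh1964}.

\begin{lemma}
\label{proof:lemma1}
Let $p$, $p'$ and $Q\ge 1$ be integers.  Suppose that one of $p,p'$ is congruent
to $-1$ modulo $Q$ and that the other is $\mu$-regular modulo $Q$.
\begin{itemize}
\item[$1)$] If $k,\ell,\ell'$ are positive integers with
 $k\equiv p'\ell-p\ell'\pmod Q$, then $k\ell\ell'\ge\mu Q/2$.
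\item[$2)$] If $x,h,h'$ are positive integers with $h\equiv px$ and
 $h'\equiv p'x\pmod Q$, then $xhh'\ge\mu Q^2/2$.
\end{itemize}
\end{lemma}

\begin{proof}
All congruences are modulo $Q$.  In part 1), suppose first that $p'\equiv-1$ and
that $p$ is $\mu$-regular.  Then $k+\ell\equiv-p\ell'$, and so
$2k\ell\ell'\ge(k+\ell)\ell'\ge\mu Q$.  Suppose next that $p\equiv-1$ and that
$p'$ is $\mu$-regular.  Then $k-\ell'\equiv p'\ell$.  If $k\neq\ell'$, we get
$k\ell\ell'\ge|k-\ell'|\,\ell\ge\mu Q$.  If $k=\ell'$, then $Q$ divides $\ell$
and so $k\ell\ell'\ge Q$.

In part 2), we may assume by symmetry that $p'\equiv-1$ and that $p$ is
$\mu$-regular.  Then $Q$ divides $x+h'$, thus $\max(x,h')\ge Q/2$.  Since
$h\equiv px\equiv-ph'$, we also have $h\min(x,h')\ge\mu Q$.  The conclusion
follows by multiplying these two estimates.
\end{proof}

From now on, we fix a $\mu$-chain $(\alpha_i,\beta_i)=(a_i/Q_i,b_i/R_i)$.

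\begin{lemma}
\label{proof:lemma2}
The chain converges to a point $(\alpha,\beta)$.  For each $j\ge0$, the
difference $\beta_j-\beta$ is at most $4/3$ times the decrease at the first
$\beta$-step of index $\ge j$, and is zero if there is no such step.  The same
holds for $\alpha_j-\alpha$ and $\alpha$-steps.  In particular,
\begin{equation}
\label{proof:eq:tail}
 0\le\alpha_j-\alpha\le\frac{2}{3Q_j^2R_j}
 \et
 0\le\beta_j-\beta\le\frac{2}{3Q_jR_j^2}.
\end{equation}
\end{lemma}

\begin{proof}
If $R<R'<R''$ are three successive denominators of the second coordinate, then
$R''\ge4R$ by (C1), thus $1/(R'R'')\le 1/(4RR')$.  So the successive decreases
are dominated by a geometric series of ratio $1/4$.  The first decrease from
index $j$ on is $1/(R_jR')$ for an integer $R'\ge2Q_jR_j$.  The first coordinate
is treated in the same way.
\end{proof}

\subsection*{Proof of part 1)}
Put $X=n\alpha-r$, $Y=n\beta-s$, $X_i=n\alpha_i-r$ and $Y_i=n\beta_i-s$.  The
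sequences $(X_i)$ and $(Y_i)$ are non-increasing, with limits $X>0$ and $Y>0$.
Call the step of index $i$ \emph{large} if $X_i-X_{i+1}\ge X$ or
$Y_i-Y_{i+1}\ge Y$.  There are finitely many large steps.  If no step of index
$\ge j$ is large, then Lemma \ref{proof:lemma2} gives
\begin{equation}
\label{proof:eq:XY}
 X_j\le \frac73X \et Y_j\le\frac73Y.
\end{equation}
If there is no large step at all, this applies with $j=0$.  As $X_0=-r$ and
$Y_0=-s$ are positive integers, we then get $nXY\ge 9/49$, and we are done.

Otherwise, let $i$ be the index of the last large step, so that
\eqref{proof:eq:XY} holds with $j=i+1$.  By symmetry, we may assume that it is a
$\beta$-step, from $(a/Q,b/R)$ to $(a/Q,b'/R')$.  Then
$Y_i-Y_{i+1}=n/(RR')\ge Y$, and so
\begin{equation}
\label{proof:eq:Yi}
 Y_i\le\frac{n}{RR'}+\frac73Y\le\frac{10\,n}{3RR'}.
\end{equation}
Consider the positive integers
\[
 k=QX_{i+1}=na-rQ,\quad \ell=RY_i=nb-sR,\quad \ell'=R'Y_{i+1}=nb'-sR'.
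\]
By (C1), we have $R'\ell-R\ell'=n$, thus
$k\equiv(R'a)\ell-(Ra)\ell'\pmod Q$.  In view of (C2), Lemma \ref{proof:lemma1}
gives $k\ell\ell'\ge\mu Q/2$.  Using \eqref{proof:eq:Yi} and
\eqref{proof:eq:XY}, we conclude that
\[
 nXY\ge\frac{3R'\ell}{10}\cdot\frac{3k}{7Q}\cdot\frac{3\ell'}{7R'}
  =\frac{27\,k\ell\ell'}{490\,Q}\ge\frac{27\mu}{980}\ge\frac{\mu}{37}.
\]

\subsection*{Proof of part 2)}
The sequence $Z_i=x\alpha_i+y\beta_i-z$ decreases to $Z=x\alpha+y\beta-z>0$.
This time, call the step of index $i$ \emph{large} if $Z_i-Z_{i+1}\ge Z$.  If no
step of index $\ge j$ is large, then Lemma \ref{proof:lemma2}, applied to both
coordinates, gives
\[
 Z_j\le Z+\frac43Z+\frac43Z=\frac{11}{3}Z.
\]
If there is no large step, we get $xyZ\ge 3/11$, since $Z_0$ is a positive
integer.  Otherwise, let $i$ be the index of the last large step.  Again, we may
assume that it is a $\beta$-step, from $(a/Q,b/R)$ to $(a/Q,b'/R')$.  Then
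$Z_i-Z_{i+1}=y/(RR')\ge Z$, and so
\[
 Z_{i+1}\le\frac{11}{3}Z \et Z_i\le\frac{14\,y}{3RR'}.
\]
The numbers $h=QRZ_i$ and $h'=QR'Z_{i+1}$ are positive integers, congruent
modulo $Q$ to $(Ra)x$ and $(R'a)x$ respectively.  Thus Lemma \ref{proof:lemma1}
gives $xhh'\ge\mu Q^2/2$, and
\[
 xyZ\ge x\cdot\frac{3R'h}{14Q}\cdot\frac{3h'}{11QR'}
  =\frac{9\,xhh'}{154\,Q^2}\ge\frac{9\mu}{308}\ge\frac{\mu}{37}.
\]

\subsection*{Proof of part 3)}
Suppose that the chain is complete.  Then $Q_i$ and $R_i$ tend to infinity.  Let
$x,y,z$ be integers with $x\alpha+y\beta=z$.  By \eqref{proof:eq:tail}, the
integer $Q_iR_i(x\alpha_i+y\beta_i-z)$ has absolute value at most
$|x|/Q_i+|y|/R_i$.  Thus $x\alpha_i+y\beta_i=z$ for each large enough $i$.
Comparing this relation before and after an $\alpha$-step gives $x=0$, and doing
so for a $\beta$-step gives $y=0$.  So $1,\alpha,\beta$ are linearly independent
over $\bQ$.  Finally, \eqref{proof:eq:tail} shows that
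\[
 Q_i\{-Q_i\alpha\}=Q_i^2(\alpha_i-\alpha)\le 1/R_i
 \et
 R_i\{-R_i\beta\}=R_i^2(\beta_i-\beta)\le 1/Q_i,
\]
and both bounds tend to zero.

\section{Construction of chains and proof of Theorem \ref{intro:thm1}}
\label{sec:cons}

In this section, we fix an integer $M\ge4$ and set $\mu=1/(M+4)$.  The next
lemma contains the concatenation announced in Section \ref{sec:chains}.  It is
of the same nature as the folding lemma \cite{MF1973}, which Niederreiter
\cite{Ni1986} used to produce fractions with bounded partial quotients, except
that here the two words are unrelated.

\begin{lemma}
\label{cons:lemma1}
Let $Q,R\ge1$ and $b,z$ be integers with $Qb\in\cB_M(R)$ and $z\in\cB_M(Q)$.
There is an integer $T$ such that, for each integer $K$ with $4\le K\le M$, the
numbers
\[
 R'=KQR+T \et b'=(bR'-1)/R
\]
are integers which satisfy
\[
 2QR\le R'\le (M+2)QR,\qquad R'\equiv zR\pmod Q,\qquad Qb'\in\cB_M(R').
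\]
\end{lemma}

\begin{proof}
Choose $w,w'\in\cW_M$ with $Qb/R\equiv\cf{w}$ and $z/Q\equiv\cf{w'}$ modulo $1$.
By \eqref{cf:eq:mirror}, we have $\cf{\overline w}=r/R$ for an integer $r$ with
$rQb\equiv1\pmod R$.  We set
\[
 T=QR\big(\cf{w'}+\cf{\overline w}\big).
\]
This is an integer, congruent to $zR$ modulo $Q$ and to $rQ$ modulo $R$.  The
same congruences hold for $R'$.  In particular $bR'\equiv1\pmod R$, so $b'$ is
an integer.  Lemma \ref{cf:lemma1} gives $|T|<4QR/3$, which yields the bounds on
$R'$.

Since $bR'-b'R=1$, the integer $b'$ is prime to $R'$.  So is $Q$, because $z$
and $R$ are prime to $Q$.  Let $w''$ be the word made of $w$, followed by the
letter $-K$, followed by $w'$.  It belongs to $\cW_M$.  We apply
\eqref{cf:eq:delta2} to $w''$, with $i$ equal to the length of $w$.  As
$\cf{w}$ has reduced denominator $R$, this gives
\[
 \cf{w''}-\cf{w}
  =\frac{1}{R^2\big(-K-\cf{w'}-\cf{\overline w}\big)}
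  =-\frac{Q}{RR'}
  =\frac{Qb'}{R'}-\frac{Qb}{R}.
\]
Thus $Qb'/R'\equiv\cf{w''}\pmod 1$, and so $Qb'\in\cB_M(R')$.
\end{proof}

For each choice of $Q$, $R$, $b$ and of the class of $z$ modulo $Q$, we fix one
such integer $T$.

\begin{definition}
A point $(a/Q,b/R)$ is \emph{balanced} if
\[
 Ra\in\cB_M(Q) \et Qb\in\cB_M(R).
\]
\end{definition}

This condition is symmetric in the two coordinates, and it holds for
$(0/1,0/1)$.  We now show that it is restored after two suitable steps.

\begin{proposition}
\label{cons:prop}
Let $(a/Q,b/R)$ be a balanced point, let $z\in\cB_M(Q)$, and let $K,K'$ be
integers in $[4,M]$.  Let $z_0$ be an integer with $z_0Ra\equiv-1\pmod Q$.
Define $b'/R'$ by applying Lemma \ref{cons:lemma1} to $b/R$ with $z_0$ and $K$,
and define $b''/R''$ by applying it to $b'/R'$ with $z$ and $K'$.  Then
\[
 (a/Q,b/R)\longmapsto(a/Q,b'/R')\longmapsto(a/Q,b''/R'')
\]
are two $\beta$-steps, and the point $(a/Q,b''/R'')$ is balanced.
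\end{proposition}

\begin{proof}
Since $\cB_M(Q)$ contains $Ra$ and is stable under change of sign and inversion,
it contains $z_0$.  So the first application of the lemma is legitimate.  It
gives $Qb'\in\cB_M(R')$, which allows the second application, and then
$Qb''\in\cB_M(R'')$.  Condition (C1) holds for both steps.  Modulo $Q$, we have
\[
 R'a\equiv z_0Ra\equiv-1 \et R''a\equiv zR'a\equiv-z.
\]
Thus $R''a\in\cB_M(Q)$, and the last point is balanced.  By Lemma
\ref{cf:lemma2}, both $Ra$ and $R''a$ are $\mu$-regular modulo $Q$.  So (C2)
holds for both steps.
\end{proof}

We call such a pair of steps a \emph{$\beta$-move with parameter $z$}, and we
define $\alpha$-moves by exchanging the coordinates.  From a balanced point, a
move of either kind is always possible, for example with $z=z_0$.  Thus any
infinite succession of moves from $(0/1,0/1)$ produces a $\mu$-chain.  For
instance, take $K=K'=4$ and $z=z_0$ throughout, alternate the two kinds of
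moves, and use the words formed in the proof of Lemma \ref{cons:lemma1}.  This
gives an explicit complete $(1/8)$-chain, which begins with
\[
 (0,0),\quad \Big(0,-\frac14\Big),\quad \Big(0,-\frac4{15}\Big),\quad
 \Big(-\frac1{64},-\frac4{15}\Big),\quad \Big(-\frac{68}{4351},-\frac4{15}\Big).
\]
By Theorem \ref{chains:thm}, its limit already belongs to $\cE$.  To obtain
algebraic independence, and later to estimate the dimension, we need to know
that different parameters lead to different limits.

\begin{lemma}
\label{cons:lemma2}
Put $C=(M+2)^2$.  Suppose that two chains coincide up to the middle point
$(a/Q,b'/R')$ of a $\beta$-move, that $Q\ge C$, and that they finish this move
with parameters which are distinct modulo $Q$.  Then the second coordinates of
their limits differ by at least $1/(2CQ^2R'^2)$.
\end{lemma}

\begin{proof}
Let $S_1$ and $S_2$ be the two denominators $R''$ reached at the end of the
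move.  They are distinct modulo $Q$, since $R'$ is prime to $Q$.  By (C1), they
are congruent modulo $R'$.  So the two second coordinates reached differ by
\[
 \Big|\frac{1}{R'S_1}-\frac{1}{R'S_2}\Big|
 \ge\frac{1}{S_1S_2}\ge\frac{1}{CQ^2R'^2}.
\]
Since $S_1,S_2\ge2QR'$, estimate \eqref{proof:eq:tail} shows that each of them
lies within $1/(6Q^3R'^2)$ of the corresponding limit.  As $Q\ge C$, the
conclusion follows.
\end{proof}

\subsection*{Proof of Theorem \ref{intro:thm1}}
We take $M=4$, so that $\mu=1/8$ and $C=36$.  Since $\mu/37>1/300$, it suffices,
by Theorem \ref{chains:thm}, to construct a $\mu$-chain whose limit has
algebraically independent coordinates.  Indeed, the fractional parts in
Theorem \ref{intro:thm1} are then non-zero.

Let $P_1,P_2,\dots$ be the non-zero elements of $\bZ[X,Y]$.  We build the chain
in stages, each consisting of a positive finite number of moves.  Stage $j$ will
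ensure that $P_j$ does not vanish at the limit, however the chain is continued.

The polynomial $P_j(t,Y)\in\bR[Y]$ is zero for at most finitely many $t\in\bR$.
We begin stage $j$ with one or more $\alpha$-moves, until the first coordinate
$a/Q$ satisfies $Q\ge36$ and $P_j(a/Q,Y)\neq0$.  Consider the chains which
continue from there with $\beta$-moves only.  At each of these moves, there are
at least two choices for the parameter modulo $Q$, namely $\pm z_0$.  By Lemma
\ref{cons:lemma2}, these chains have infinitely many distinct limits.  So one of
them has a limit $(a/Q,\beta^*)$ with a neighbourhood $V$ on which $P_j$ does
not vanish.  By \eqref{proof:eq:tail}, the limit of any chain which passes
through a point $(a/Q,b/R)$ is within $1/R$ of that point in each coordinate.
Thus, if we follow the selected chain for sufficiently many moves, every
continuation has its limit in $V$.  This ends stage $j$ and completes the proof.

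\section{Proof of Theorem \ref{intro:thm2} and deduction of the corollaries}
\label{sec:dim}

The number of available parameters in a move is the number of classes in
$\cB_M(Q)$.  We bound it from below with the following result.

\begin{theorem}[Shkredov]
\label{dim:thm:S}
There is an absolute constant $P$ with the following property.  For each
$\epsilon>0$, there are integers $M_0$ and $Q^*$ such that, for each integer
$Q\ge Q^*$ with no prime factor $\le P$, at least $Q^{1-\epsilon}$ reduced
fractions $z/Q$ in $(0,1)$ have all their partial quotients bounded by $M_0$.
\end{theorem}

This is a special case of \cite[Theorem 8]{Shk2026}.  For each large $M$, that
theorem provides $Q^{2w_M-1-o(1)}$ such fractions with partial quotients at most
$100M$.  Here $w_M$ is the Hausdorff dimension of the set of real numbers whose
partial quotients are at most $M$, and it tends to $1$ as $M$ tends to infinity.

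\subsection*{Proof of Theorem \ref{intro:thm2}}
Fix $\epsilon\in(0,1/4)$, let $P$, $M_0$ and $Q^*$ be as above, and let $\Pi$ be
the product of the primes $\le P$.  We apply the results of Section
\ref{sec:cons} with $M=4+\max(M_0,\Pi)$, and we may assume that
$Q^*\ge C=(M+2)^2$.  The implied constants below depend only on $\epsilon$.  By
the remark after Definition \ref{chains:def:regular} and by Lemma
\ref{cf:lemma2}, part 2), the set $\cB_M(Q)$ contains at least $Q^{1-\epsilon}$
classes modulo $Q$ whenever $Q\ge Q^*$ is prime to $\Pi$.

If $QR$ is prime to $\Pi$ in Lemma \ref{cons:lemma1}, there is exactly one
integer $K$ with $4\le K\le\Pi+3$ for which $R'\equiv1\pmod\Pi$.  We always make
this choice, so that all denominators are prime to $\Pi$.  Starting from
$(0/1,0/1)$, we perform $\beta$-moves and $\alpha$-moves alternately.  Put
$N_0=N_1=1$ and, for $j\ge1$, let $N_{j+1}$ be the denominator produced by the
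$j$-th move.  During that move, one coordinate keeps the denominator $N_j$,
while the denominator of the other goes from $N_{j-1}$ to $N_{j+1}$.  If
$N_j<Q^*$, we use the parameter $z_0$.  Otherwise, we choose the parameter
uniformly at random among the classes of $\cB_M(N_j)$.

This defines a random complete chain.  Let $\nu$ be the distribution of its
limit.  By Theorem \ref{chains:thm}, all the possible limits lie in $\cE$.  We
claim that each Borel set $U\subseteq\bR^2$ of diameter $d$ satisfies
\begin{equation}
\label{dim:eq:claim}
 \nu(U)\ll d^{\,s}
 \quad\text{where}\quad
 s=\frac{1/\sqrt2-2\epsilon}{1+2\sqrt2}.
\end{equation}
By the mass distribution principle \cite[Section 4.1]{Fa2003}, it will follow
that the set of these limits has Hausdorff dimension at least $s$.  Since $s$
tends to $1/(4+\sqrt2)$ as $\epsilon$ tends to $0$, this will prove the theorem.

We first estimate the denominators.  Lemma \ref{cons:lemma1} gives
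\begin{equation}
\label{dim:eq:N}
 4N_j^2N_{j-1}\le N_{j+1}\le CN_j^2N_{j-1}\quad(j\ge1).
\end{equation}
Put $\lambda=1+\sqrt2$ and $e_j=\log N_{j+1}-\lambda\log N_j$.  Since
$2-\lambda=-1/\lambda$, we deduce that $e_j=-e_{j-1}/\lambda+O(1)$.  As $e_0=0$,
this gives $e_j=O(1)$, uniformly in all choices.  Thus $N_{j+1}\asymp N_j^\lambda$
and, by summation,
\[
 \log(N_1\cdots N_j)=\frac{\lambda}{\lambda-1}\log N_j+O(j)
  =\Big(1+\frac1{\sqrt2}\Big)\log N_j+O(j).
\]
By \eqref{dim:eq:N}, we also have $\log N_j\ge2^{j-2}$ for $j\ge2$.  So the
number of moves with $N_j<Q^*$ is bounded, and the probability of any given
sequence of $j$ first moves is
\begin{equation}
\label{dim:eq:mass}
 \ll(N_1\cdots N_j)^{-1+\epsilon}\ll N_j^{-1-1/\sqrt2+2\epsilon}.
\end{equation}

Now consider those of our chains whose limits lie in $U$.  If there is at most
one, then $\nu(U)=0$ by \eqref{dim:eq:mass}.  Otherwise, let the $j$-th move be
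the first at which two of them differ.  All of them share the same value
$N=N_j\ge Q^*$, and the same first step in this move.  That step produces a
denominator $R'\asymp NN_{j-1}$, so that $NR'\asymp N^\lambda$.  Let $t\ge2$ be
the number of classes of parameters that these chains use in the $j$-th move.
By Lemma \ref{cons:lemma2}, or its analogue for $\alpha$-moves, the projection
of $U$ on one of the axes contains $t$ points at mutual distances
$\gg N^{-2\lambda}$.  Thus $t\le2(t-1)\ll dN^{2\lambda}$.  As we also have
$t\le N$ and $0<s<1$, we obtain
\[
 t\ll(dN^{2\lambda})^sN^{1-s}
  =d^{\,s}N^{1+(2\lambda-1)s}
  =d^{\,s}N^{1+1/\sqrt2-2\epsilon}.
\]
By \eqref{dim:eq:mass}, this yields
$\nu(U)\ll tN^{-1-1/\sqrt2+2\epsilon}\ll d^{\,s}$, which is
\eqref{dim:eq:claim}.

\subsection*{Proof of Corollary \ref{intro:cor1}}
Upon changing the signs of the coordinates, we may assume that the given choice
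is $(+1,+1)$.  Let $\cE'$ be the set of points $(\alpha,\beta)$, with
$1,\alpha,\beta$ linearly independent over $\bQ$, such that
\[
 \inf_{n\ge1}n\{n\alpha\}\{n\beta\}>0
 \et
 \inf_{n\ge1}n\{-n\alpha\}=\inf_{n\ge1}n\{-n\beta\}=0.
\]
For such a point, the choice $(+1,+1)$ is not attainable.  The choices
$(-1,\pm1)$ are attainable, as we see by taking $r=\lceil n\alpha\rceil$ and
$s=\lfloor n\beta\rfloor$ or $s=\lceil n\beta\rceil$.  By symmetry, so is
$(+1,-1)$.  By Theorem \ref{chains:thm}, the set $\cE'$ contains the limits of
all complete chains.  So the preceding proof shows that its dimension is at
least $1/(4+\sqrt2)$.

The set $\cE'$ is invariant under rational translations.  Indeed, suppose that
$(\alpha,\beta)\in\cE'$, and that $q(\alpha'-\alpha)$ and $q(\beta'-\beta)$ are
integers for some integer $q\ge1$.  Since $\{qt\}\le q\{t\}$ for each $t\in\bR$,
we have
\[
 qn\{qn\alpha\}\{qn\beta\}\le q^3\,n\{n\alpha'\}\{n\beta'\},
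 \qquad
 qn\{-qn\alpha'\}\le q^2\,n\{-n\alpha\}
\]
for each $n\ge1$, together with the analogue of the second inequality for
$\beta'$.  Thus $(\alpha',\beta')\in\cE'$.  As the rational translates of a
non-empty open set form a countable cover of $\bR^2$, the intersection of $\cE'$
with such a set has the same dimension as $\cE'$.

\subsection*{Proof of Corollary \ref{intro:cor2}}
Take $\alpha$ and $\beta$ as in Theorem \ref{intro:thm1}.  The product of
$n^t\{n\alpha\}$ and $n^{1-t}\{n\beta\}$ is at least $1/300>1/18^2$, so the
larger of these two numbers exceeds $1/18$.

\end{document}
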